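\documentclass{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Speh}{\operatorname{Speh}}
\newcommand{\Sh}{\operatorname{Sh}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ordr}{\mathfrak{o}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\Iw}{\mathcal{I}}
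\newcommand{\sctn}{\mathbf{s}}
\newcommand{\bs}{\backslash}
\newcommand{\bas}[1]{\underline{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\begin{document}

\title[The global metaplectic correspondence]
{The Shimura correspondence for the discrete spectrum of metaplectic covers of the general linear group over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field containing the $n$-th roots of unity.
Shimura's lift has long been expected to extend to the $n$-fold Kazhdan--Patterson covers of $\GL_r$ over $F$.
We construct it on the whole discrete spectrum, for all $n$ and $r$ and with no local hypothesis.
We prove a character relation at every place and determine the image and the fibers.
This classifies the cuspidal and the residual spectrum of the covers.
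\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the early examples of functoriality is Shimura's lift from modular forms of half-integral weight to modular forms of integral weight \cite{Shi}.
In adelic terms, it takes genuine automorphic representations of the double cover of $\GL_2$ to automorphic representations of $\GL_2$.
Flicker extended it to $n$-fold covers of $\GL_2$ \cite{Fli80}.
Kazhdan and Patterson, having introduced the $n$-fold covers of $\GL_r$ \cite{KP84}, proposed to do the same in every rank \cite{KP86}.
The expectation is that a discrete automorphic representation of the cover has the Hecke eigenvalues of a discrete automorphic representation of $\GL_r$,
and that their local characters are related through the map $x\mapsto x^n$.

Much of the local theory is now in place.
The local correspondence was studied by Flicker--Kazhdan \cite{FK86}, Adams--Huang \cite{AH} and Zou \cite{Zou}.
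Kaplan, Lapid and Zou \cite{KLZ} classified the irreducible representations of the $p$-adic covers in terms of segments of cuspidal ones.
(See \cite{GWZ} for recent developments.)

Less is known globally.
The simple trace formula of \cite{FK86} only sees representations with a supercuspidal component.
Mezo \cite{Mez} compared the full invariant trace formulas, but under a coprimality assumption on $n$.
Already the case $n=r=3$ is the subject of an ongoing project of Friedberg and Offen \cite{FO}.
Meanwhile, consequences of the lift have been taken as hypotheses, for instance in Suzuki's construction of residual representations \cite{Suz}
and, for a related cover, in the doubling method \cite{Kap}.

The purpose of this paper is to establish the correspondence for all Kazhdan--Patterson covers over number fields.
Recall that by M\oe glin--Waldspurger \cite{MW89}, the discrete spectrum of the general linear groups consists of the representations $\Speh(\sigma,b)$,
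where $\sigma$ is cuspidal and $b\ge1$. We show the following. (The precise statement is Theorem \ref{thm: main}.)
\begin{itemize}
\item Every genuine discrete automorphic representation of the cover lifts to some $\Speh(\sigma,b)$, with a character relation at every place.
It is determined by its lift and its central character.
\item There is an explicit divisor $a(\sigma)$ of $n$, read off from the local components of $\sigma$, such that $\Speh(\sigma,b)$ is a lift if and only if $a(\sigma)\mid b$.
\item The representations lifting to $\Speh(\sigma,b)$ are cuspidal if $b=a(\sigma)$.
Otherwise, they are residues of Eisenstein series induced from $b/a(\sigma)$ copies of the cuspidal ones.
\end{itemize}
Thus, the answer has the same shape as the global Jacquet--Langlands correspondence of Badulescu and Renard \cite{Bad,BR}.

The main obstacle has been the non-elliptic part of the trace formula.
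We avoid it altogether. No weighted orbital integral appears below, and the fundamental lemma is needed only for the unit element.
Instead, we show in \S\ref{sec: trace} that the discrete trace attached to a system of Hecke eigenvalues is a \emph{limit} of regular elliptic terms,
provided that the system does not occur in the continuous spectrum.
The argument combines two known devices.
The first is that a very regular Iwahori function at one place eliminates the non-elliptic rational classes. It goes back to Flicker and Kazhdan \cite{FK88,Fli90}.
The second is the annihilation of Eisenstein series by multipliers, due to Lindenstrauss--Venkatesh \cite{LV} and Beuzart-Plessis--Liu--Zhang--Zhu \cite{BLZZ}.
We only annihilate finitely many families of Eisenstein series, which can be done with compact support.
The rest of the spectrum is made exponentially small by taking high powers of one operator.
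By a convexity argument, this also works for residual representations and for cusp forms that are nearly equivalent to them,
which no multiplier can separate from the Eisenstein series.

A second obstacle is that this method is blind to eigenvalues embedded in the continuous spectrum.
We exclude them in \S\ref{sec: seg} by forming Eisenstein series on larger groups and applying the trace identity to their residues.
The same Eisenstein series determine the fibers of the lift.
For this we need a global form of the metaplectic tensor product (\S\ref{sec: mtp}), which we adapt from Takeda \cite{Tak}.
As in \cite{KLZ}, it is convenient to work up to twists by characters of order dividing $n$.

\section{Notation and preliminaries}

\subsection{Kazhdan--Patterson covering groups}

Let $F$ be a number field whose group $\mu_n$ of $n$-th roots of unity has order $n$, and let $\A$ be its ring of adeles.
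At a finite place, $\ordr$, $\varpi$ and $q$ have their usual meaning.
We write $(\cdot,\cdot)$ for the $n$-th order Hilbert symbol and $(\cdot,\cdot)_2$ for the quadratic one.
Fix a faithful character $\epsilon$ of $\mu_n$ and an integer $c$, and put $c'=2c+1$.

Following \cite{KLZ}, we underline linear objects. Thus, $\bas G_{r,v}=\GL_r(F_v)$ and $\bas G_r=\GL_r(\A)$,
while $G_{r,v}$ and $G_r$ are their $n$-fold covers with twisting parameter $c$. Let $\sctn$ be the standard section of $G_{r,v}$.
Whatever we say about the covers applies to the linear groups, by taking $n=1$.
We use the following facts (see \cite[\S0]{KP84}, \cite{BLS}, \cite[\S4.1]{KLZ}).
\begin{itemize}
\item For a composition $\beta=(r_1,\dots,r_k)$ of $r$, let $P_\beta$ be the standard parabolic subgroup and $G_\beta$ its Levi subgroup.
Locally and globally, $G_{r_i}$ embeds in $G_\beta$ as the $i$-th block. Elements of different blocks satisfy
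\begin{equation}\label{eq: blocks}
[g_i,g_j]=(\det g_i,\det g_j)^{c'}.
\end{equation}
For $r=1$ the cocycle is $(x,y)^c$.
\item If $E$ is an \'etale subalgebra of the matrix algebra, $z\in E^\times$, and $g$ centralizes $E$, then
\begin{equation}\label{eq: comm}
[z,g]=(z,{\det}_Eg)_E^{-1}\,(\det z,\det g)^{c'}.
\end{equation}
(For maximal tori this is \cite[Proposition 0.1.5]{KP84}. The general case follows since both sides are characters of $g$.)
For a scalar $z$ we get $[z,g]=(z,\det g)^{rc'-1}$.
\item The covers split canonically over unipotent radicals, over $\Gamma_r=\GL_r(F)$, and over $K_v=\GL_r(\ordr)$ for finite $v\nmid n$.
These splittings are compatible with the blocks, and the last two agree with $\sctn$ on diagonal matrices.
\end{itemize}

Let $H_{r,v}=\{g\in G_{r,v}\mid\det g\in F_v^{\times n}\}$. By \eqref{eq: blocks}, the block $H_{r_i,v}$ commutes with all the other blocks.
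Let $A\simeq\R_{>0}$ be the group of positive scalars, embedded diagonally at the archimedean places and lifted to the center of $G_r$.
Define $A_\beta\simeq A^k$ and $\Gamma_\beta$ blockwise.

Representations and automorphic forms are genuine, that is, $\mu_n$ acts by $\epsilon$.
Test functions are smooth, compactly supported and transform by $\epsilon^{-1}$.
All integrals are taken over the linear groups, with the same measures for the cover and for the linear group.
If the cover is split over a compact open subgroup $J$, then $e_J$ is the corresponding idempotent.
We write $\pi[s]=\pi\cdot\abs{\det}^{s/n}$. Accordingly, $\bas\pi[s]=\bas\pi\cdot\abs{\det}^s$.

\subsection{Weights}\label{sec: weights}

Let $v\nmid n$ be finite, let $B=TU$ be the standard Borel subgroup and let $\Iw=\Iw_v\le K=K_v$ be the Iwahori subgroup.
For $\lambda\in\Z^r$, the element $t_\lambda=\sctn(\varpi^{n\lambda})$ is central in $T$.
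A \emph{weight} of an admissible representation $\pi$ is a point $y\in(\C^\times)^r$ such that $t_\lambda\mapsto y^\lambda$
occurs in the $T(\ordr)$-invariants of the normalized Jacquet module $r_B(\pi)$.

An irreducible representation of $T$ has at most a line of $T(\ordr)$-invariants \cite[\S I.1]{KP84}.
Hence, the weights of an unramified principal series are the $r!$ permutations of one point $y$, counted with multiplicity.
We call the multiset $\psi(\pi)=\{y_1,\dots,y_r\}$ the \emph{Satake parameter} of its spherical subquotient $\pi$.
It determines, and is determined by, the eigenvalues of the Hecke operators $e_Kt_\lambda e_K$ on the line $\pi^K$.
These are the only spherical Hecke operators that we use.
We have $\psi(\pi[s])=q^{-s}\psi(\pi)$. If $\pi$ is unitary, then $\psi(\pi)$ is stable under $y\mapsto\bar y^{-1}$.
The same holds blockwise for $G_\beta$.

Let $\Lambda^+=\{\lambda\in\Z^r\mid\lambda_1\ge\dots\ge\lambda_r\}$. We call $\lambda\in\Lambda^+$ \emph{regular} if all the inequalities are strict. Put
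\[
\theta_\lambda=\delta_B(t_\lambda)^{-\frac12}\,e_\Iw t_\lambda e_\Iw,\qquad\lambda\in\Lambda^+.
\]
Then $\theta_\lambda\theta_{\lambda'}=\theta_{\lambda+\lambda'}$.
The projection $\pi^\Iw\rightarrow r_B(\pi)^{T(\ordr)}$ is onto and takes $\theta_\lambda$ to $t_\lambda$.
For regular $\lambda$, the operator $\theta_\lambda$ is nilpotent on its kernel.
(See \cite[\S4.1]{Cas}. These are consequences of the Iwahori factorization, so the cover plays no role.)

\begin{lemma}\label{lem: top}
Suppose that $\abs{y_1}\ge\dots\ge\abs{y_r}$. An irreducible representation has the weight $y$ if and only if it is spherical with Satake parameter $\{y_1,\dots,y_r\}$.
In this case, the multiplicity of $y$ is the order of its stabilizer in the symmetric group.
\end{lemma}

\begin{proof}
Let $\beta$ group together the coordinates of equal absolute value.
A principal series attached to $y$ is induced from a principal series $\tau$ of $G_\beta$ that is unitary up to a twist.
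By \cite[Proposition 5.1 and \S7.2]{KLZ}, $\tau$ is irreducible.
By the Langlands classification \cite{BJ}, $\Ind\tau$ has a unique irreducible subrepresentation $\pi$,
namely the image of the convergent intertwining operator from the standard module.
This operator multiplies the spherical vector by
\[
\prod_{\abs{y_j}<\abs{y_i}}\frac{1-q^{-1}y_j/y_i}{1-y_j/y_i}\ne0
\]
(see \cite[\S I.2]{KP84}). Hence, $\pi$ is the spherical subquotient.
The Jacquet module of $\pi$ along $P_\beta$ surjects onto $\tau$, and $y$ has the asserted multiplicity in both $\tau$ and $\Ind\tau$. Thus, it has this multiplicity in $\pi$.
Conversely, by Frobenius reciprocity, an irreducible representation with the weight $y$ embeds in such a principal series.
\end{proof}

\subsection{Multipliers}\label{sec: mult}

Infinitesimal characters of $G_{r,\infty}$ are points of $\mathfrak h_\C^*/W_\infty$, where $\mathfrak h=(\R^r)^{\Hom(F,\C)}$ and $W_\infty$ is a product of symmetric groups.
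We denote by $\xi_\pi$ the infinitesimal character of $\pi$ \emph{multiplied by $n$}.
The real part of $\xi_\pi$ is bounded as $\pi$ ranges over the irreducible unitary representations containing a given $K_\infty$-type.

Let $\mathcal E$ be the algebra of Fourier--Laplace transforms of $W_\infty$-invariant compactly supported distributions on $\mathfrak h$.
Arthur's multiplier theorem \cite[Theorem III.4.2]{Art} holds for groups of Harish-Chandra class.
It attaches to $\alpha\in\mathcal E$ and a $K_\infty$-finite test function $f$ a unique such function $\alpha f$ with $\pi(\alpha f)=\alpha(\xi_\pi)\pi(f)$ for all irreducible $\pi$.
Moreover, the logarithmic radius of the support grows by at most a constant depending only on $\alpha$.
By uniqueness, this operation commutes with multiplication by sign characters. Hence, it preserves the property of being supported in $H_{r,\infty}$.

\subsection{Parameters}\label{sec: param}

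A \emph{parameter} is a family $\psi=(\psi_v)$ of Satake parameters, defined and considered up to finitely many places.
We write $\boxplus$ for the union of multisets and $\psi[s]=(q_v^{-s}\psi_v)$.
The letter $\sigma$ always denotes a unitary cuspidal automorphic representation of some $\GL_d(\A)$, which we identify with its parameter.
By Jacquet--Shalika \cite{JS}, an expression $\psi=\boxplus_i\sigma_i[x_i]$ with real $x_i$ is unique if it exists.
We call $\sigma_i[x_i]$ the \emph{constituents} of $\psi$ and $x_i$ their \emph{exponents}.

A \emph{segment} is a parameter of the form
\[
(\sigma,b)=\sigma[\tfrac{1-b}2]\boxplus\sigma[\tfrac{3-b}2]\boxplus\dots\boxplus\sigma[\tfrac{b-1}2].
\]
By \cite{MW89}, the discrete spectrum of the linear groups is multiplicity free, and it consists of one representation $\Speh(\sigma,b)$ for each segment.
A parameter is \emph{of Arthur type} if it is a sum of segments. Such a parameter is stable under $\sigma[x]\mapsto\sigma[-x]$, and
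\begin{equation}\label{eq: count}
\text{the number of its segments is the number of constituents of exponent $0$ or $\tfrac12$.}
\end{equation}

\subsection{Automorphic forms}\label{sec: forms}

Let $\Aut_\beta$ be the space of square-integrable automorphic forms on $A_\beta\Gamma_\beta\bs G_\beta$. It is a direct sum of irreducible modules.
Let $\Aut(\psi)\subset\Aut_r$ be the sum of the irreducible submodules with parameter $\psi$.
We say that $\psi$ is \emph{discrete} (resp., \emph{cuspidal}) if $\Aut(\psi[s])$ contains a nonzero form (resp., cusp form) for some imaginary $s$.
The central elements $\sctn(z^nI_r)$, $z\in\A^\times$, act on a form with parameter $\psi$ by the Hecke character with parameter $\det\psi$.
In particular, the parameter of an automorphic form determines its exponent along $A$.

We use the following facts from \cite{MW95}, where they are proved for covering groups.
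\begin{enumerate}
\item[(A1)] An automorphic form is determined by the cuspidal projections of its constant terms. An Eisenstein series has the same singularities as these projections.
Square-integrability is decided by Langlands's criterion on their exponents \cite[I.3, I.4.10, I.4.11]{MW95}.
\item[(A2)] Let $M(s)$ be the intertwining operator for cusp forms in $\Aut_{(r_1,r_2)}$.
Its poles in $\Re s>0$ are real and simple, and there are none if $r_1\ne r_2$.
At a pole, the residue of the Eisenstein series is nonzero and square-integrable.
On each vector, $M(s)$ is bounded as $\abs{\Im s}\rightarrow\infty$ in vertical strips in $\Re s>0$ \cite[IV.3]{MW95}.
\item[(A3)] Decompose each $\Aut_\beta$ into irreducibles $\rho$, and let $\mathfrak a_\beta=\{\nu\in\R^k\mid\sum r_i\nu_i=0\}$.
Let $I(\rho,\nu)$ be induced from $\rho\cdot\prod\abs{\det g_i}^{\nu_i/n}$. We call $(\beta,\rho)$ a \emph{family}.
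Then $L^2(A\Gamma_r\bs G_r)$ embeds in the Hilbert sum, over all families, of the direct integrals of $I(\rho,\nu)$ over $\nu\in\mathrm i\mathfrak a_\beta$.
For a given level and $K_\infty$-type, only finitely many families have $\norm{\xi_\rho}$ below a given bound.
Indeed, this is so for cuspidal data, and each cuspidal datum gives rise to finitely many families \cite[V.3, VI.2]{MW95}.
\end{enumerate}
We say that $\psi$ \emph{occurs in the continuous spectrum} if it is the parameter of some $I(\rho,\nu)$ with $k>1$ and $\nu$ imaginary.
Note that $\xi_\rho$ is orthogonal to $\mathfrak a_\beta$, embedded diagonally in $\mathfrak h^*$, and that $\xi_{I(\rho,\nu)}=\xi_\rho+\nu$.

\section{Transfer of orbital integrals}\label{sec: transfer}

The results of this section are essentially due to Kazhdan--Patterson \cite{KP86} and Flicker--Kazhdan \cite{FK86}, and in the real case to Adams--Huang \cite{AH}.
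We prove what we need, in order to have it for all $n$ and $r$ with a single sign convention.

\subsection{The $n$-th power map}

Fix a place $v$. We say that $x\in\bas G_{r,v}$ is \emph{$n$-regular} if $x^n$ is regular semisimple. Let
\[
x^*=u(x)\,\tilde x^n\in H_{r,v},
\]
where $\tilde x$ is any lift of $x$ and $u(x)$ is the following sign.

If $n$ is odd, then $u(x)=1$.
If $n$ is even, we assume that no two eigenvalues of $x$ add up to zero. (This holds if $x$ is $n$-regular or scalar.)
Consider the quadratic form $Q_x(Y)=\tr(xY^2)$ on $r\times r$ matrices. In terms of the eigenvalues $x_i$ of $x$,
\begin{equation}\label{eq: detQ}
\det Q_x/\det Q_1=\prod_{i,j}\frac{x_i+x_j}2\in\det x\cdot F_v^{\times2}.
\end{equation}
Let $q_x$ be the virtual form obtained from $Q_x$ by subtracting $\binom r2$ hyperbolic planes. It has rank $r$ and determinant $\det x$. We put
\[
u(x)=w_2(q_x)\,(\det x,-1)_2^c,
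\]
where $w_2$ is the Hasse invariant, normalized by $w_2\langle a_1,\dots,a_r\rangle=\prod_{i<j}(a_i,a_j)_2$.
The function $u$ is locally constant and conjugation invariant, and $u(1)=1$.

\begin{lemma}\label{lem: star}\
\begin{enumerate}
\item We have $\diag(x_1,\dots,x_k)^*=x_1^*\cdots x_k^*$ in $G_{\beta,v}$. If $r=1$, then $x^*=\sctn(x^n)$.
\item We have $(zx)^*=\sctn(z^n)x^*$ for scalar $z$. If $x$ is $n$-regular, then $x^*$ depends only on $x^n$.
\item If $\gamma\in\Gamma_r$ is $n$-regular, then $\prod_v\gamma_v^*$ is the element $\gamma^n$ of $\Gamma_r\le G_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ and $y$ commute, then $(\tilde x\tilde y)^n=\tilde x^n\tilde y^n[y,x]^{n(n-1)/2}$. The last factor is trivial for odd $n$.
For even $n$, it is $(\det x_1,\det x_2)_2$ for two blocks $x_1,x_2$, and it is $(z,\det x)_2^{r-1}$ for $y=z$ scalar.
On the other hand, $q_{\diag(x_1,x_2)}=q_{x_1}+q_{x_2}$, since the two off-diagonal blocks are isotropic, and $q_{zx}=zq_x$.
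The standard formulas for the Hasse invariant give
\[
u(\diag(x_1,x_2))=u(x_1)u(x_2)(\det x_1,\det x_2)_2,\qquad u(zx)=u(z)u(x)(z,\det x)_2^{r-1}.
\]
Thus, the map is multiplicative over blocks and $(zx)^*=z^*x^*$.
For $r=1$ we have $\sctn(x)^n=\sctn(x^n)(x,x)^{cn(n-1)/2}=\sctn(x^n)u(x)$. This proves the first part and the first assertion of the second.

If $x$ is $n$-regular, we may assume that it is elliptic in some $\bas G_{\beta,v}$.
The $n$-th roots of $x^n$ are then obtained by multiplying each block by an element of $\mu_n$, which does not change $x^*$.
The last part is the product formula for the Hasse invariant and the Hilbert symbol.
\end{proof}

\subsection{Matching functions}

For a regular semisimple element $y$ with centralizer $\bas T$ in the linear group, let
\[
\Phi(y,f)=\abs{D(y)}^{\frac12}\int_{\bas T\bs\bas G_{r,v}}f(g^{-1}yg)\ dg,
\]
where $D$ is the Weyl discriminant.

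\begin{definition}
Test functions $f$ on $G_{r,v}$ and $\bas f$ on $\bas G_{r,v}$ \emph{match} if $\Phi(x^*,f)=\Phi(x,\bas f)$ for all $n$-regular $x$.
\end{definition}

The same definition applies to a finite set of places.
For a virtual representation $\bas\pi$ of $\bas G_{r,v}$ with character $\Theta_{\bas\pi}$, define
\[
\Theta^*_{\bas\pi}(f)=\sum_{\bas T}\abs{W_{\bas T}}^{-1}\int_{\bas T}\abs{D(x)}^{\frac12}\Theta_{\bas\pi}(x)\Phi(x^*,f)\ dx,
\]
the sum being over the conjugacy classes of maximal tori.
This distribution is given by the genuine function that is supported over the $n$-th powers and satisfies
\begin{equation}\label{eq: lift}
\abs{D(x^n)}^{\frac12}\Theta^*_{\bas\pi}(x^*)=\abs n_v^{-r}\sum_{y^n=x^n}\abs{D(y)}^{\frac12}\Theta_{\bas\pi}(y).
\end{equation}
By the Weyl integration formula,
\begin{equation}\label{eq: dual}
\tr\bas\pi(\bas f)=\Theta^*_{\bas\pi}(f)\quad\text{whenever $f$ and $\bas f$ match.}
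\end{equation}
The formula for induced characters and Lemma \ref{lem: star} give
\begin{equation}\label{eq: descent}
\Theta^*_{\bas\pi_1\times\dots\times\bas\pi_k}(f)=(\Theta^*_{\bas\pi_1}\otimes\dots\otimes\Theta^*_{\bas\pi_k})(f_\beta),
\end{equation}
where $f_\beta$ is the constant term of $f$ along $P_\beta$, restricted to $\prod H_{r_i,v}$.

\begin{proposition}\label{prop: finite}
Let $v$ be a finite place.
\begin{enumerate}
\item If $f$ has regular semisimple support, or if $f=e_J$ with $J$ sufficiently small, then $f$ has a match.
\item If $v\nmid n$ and $\lambda\in\Lambda^+$ is regular, then $\theta_\lambda$ matches $\bas\theta_\lambda$.
\item If $v\nmid n\cdot r!$, then $e_K$ matches $\bas e_K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) In the first case, $x\mapsto\Phi(x^*,f)$ is a smooth class function whose support meets each torus in a compact set of regular elements. Any such function is an orbital integral.

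In the second case, fix a splitting over an open subgroup $J_0$ on which $u=1$. Take $J$ so small that its elements are $n$-th powers of elements of $J_0$.
By Lemma \ref{lem: star}, $\Phi(x^*,e_J)=\Phi(x^n,\bas e_J)$.
For $\zeta\in\bas G_{r,v}$ with $\zeta^n=1$, the centralizer $\bas M$ of $\zeta$ is a Levi subgroup.
Let $\Omega\subset\bas M$ be the set of elements whose eigenvalues lie in a fixed small disc around $1$.
For small $J$, our function is supported on the conjugates of finitely many sets $\zeta\Omega$, and these are disjoint for non-conjugate $\zeta$.
On $\zeta\Omega$, the $n$-th power map is an $\bas M$-equivariant homeomorphism onto an open and closed set, and it multiplies $\abs{D^{\bas M}}$ by a constant.
By parabolic descent, $\Phi(x^n,\bas e_J)$ is therefore an orbital integral on $\bas M$ for $x\in\zeta\Omega$.
We conclude by Harish-Chandra's descent at $\zeta$.

(2) Let $t=\varpi^{n\lambda}$. Every element of $\Iw t_\lambda\Iw$ is $\Iw$-conjugate to an element of $t_\lambda T(\ordr)$,
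and distinct elements of $t\bas T(\ordr)$ are not conjugate.
Thus, for $y\in t\bas T(\ordr)$ we have $g^{-1}yg\in\Iw t\Iw$ exactly when $g\in\bas T\Iw$.
Also, $[\Iw t\Iw:\Iw]=\delta_B(t)^{-1}=\abs{D(y)}$.
If $T(\ordr)$ has volume one, it follows that $\Phi(\cdot,\theta_\lambda)$ is $1$ on $t_\lambda T(\ordr)$ and vanishes over the classes that do not meet $t\bas T(\ordr)$.
The same holds in the linear case, and the assertion follows.

(3) By parabolic descent and Lemma \ref{lem: star}, we may assume that $x$ is elliptic.
Both sides vanish unless $x$ is conjugate into $K$, so let $x\in K$.
Write $x=\zeta t$ in the field $F_v[x]$, with $\zeta$ of finite order prime to $q$ and $t$ topologically unipotent.
The fields $E_0=F_v[\zeta^n]\subset E_1=F_v[\zeta]$ are unramified over $F_v$, and $d=[E_1:E_0]$ divides $n$.
Let $\bas L_i$ be the centralizer of $E_i$. Give $K$ and $K\cap\bas L_i$ volume one.

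A lattice fixed by $x$ is a module over the integers of $E_1$. Also, $t$ and $t^n$ fix the same lattices. Hence,
\[
\Phi(x,\bas e_K)=\abs{D^{\bas L_1}(t^n)}^{\frac12}\int_{\bas T\bs\bas L_1}1_K(g^{-1}t^ng)\ dg.
\]
The same argument applies to $x^n$ and $E_0$. A topologically unipotent element has a unique topologically unipotent lift, so conjugation respects the splitting at $t^n$.
By \eqref{eq: comm} applied to $\zeta^n$, we get
\[
\Phi(x^*,e_K)=u(x)\abs{D^{\bas L_0}(t^n)}^{\frac12}\int_{\bas T\bs\bas L_0}1_K(g^{-1}t^ng)\,\kappa({\det}_{E_0}g)\ dg,
\]
where $\kappa=\epsilon((\zeta^n,\cdot)_{E_0})^{\pm1}$ is a character of $E_0^\times$ that defines the extension $E_1$.

If $d$ is odd, let $e=0$. If $d$ is even, let $\iota$ be the involution of $E_1/E_0$, let $P$ be the characteristic polynomial of $t^n$ over $E_1$,
and let $e$ be the valuation of the resultant of $P$ and $\iota P$.
Waldspurger's fundamental lemma for automorphic induction \cite{Wal} states that the two normalized integrals above differ by the factor $(-1)^e$.
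(In the form given in \cite{HH}, the factor is $\kappa(\varpi)^{\pm m}$, where $m$ is the valuation of the product of the resultants of all unordered pairs of conjugates of $P$.
One has $m\equiv ed/2\bmod d$.)

It remains to show that $u(x)=(-1)^e$. We may assume that $n$ is even, so that $q$ is odd.
An automorphism of $E_1$ taking $\zeta$ to $-\zeta$ is an involution fixing $E_0$.
Thus, if $d$ is odd, then $Q_x$ is unimodular by \eqref{eq: detQ}, and $u(x)=1$.

Suppose that $d$ is even. Then $\iota\zeta=-\zeta$, and \eqref{eq: detQ} has valuation $e[E_1:F_v]$.
The $E_1$-space $V=\{Y\mid\zeta Y=-Y\zeta\}$ is an orthogonal summand, compatibly with the lattice of integral matrices, and $Q_x$ is unimodular on its complement.
On $V$, the adjoint of $z\in E_1$ is $\iota z$. Hence, $Q_x$ is the trace of a hermitian form on $V$. Diagonalizing it, we get
\[
Q_x\vert_V\simeq\oplus_i\,\varpi^{e_i}Q_0,\qquad\sum e_i=e,\qquad Q_0(z)=\tr_{E_1/F_v}(z\cdot\iota z).
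\]
The form $Q_0$ is unimodular of even rank. Its reduction is not hyperbolic, since its Gauss sum is negative.
Therefore, $w_2(\varpi^{e_i}Q_0)=(-1)^{e_i}$. All the determinants involved have even valuation, so that $u(x)=(-1)^e$.
\end{proof}

\begin{proposition}\label{prop: arch}
Every $K_\infty$-finite test function $f$ on $G_{r,\infty}$ has a $K_\infty$-finite match $\bas f$. Moreover, $\alpha f$ matches $\alpha\bas f$ for every $\alpha\in\mathcal E$.
\end{proposition}

\begin{proof}
Let $\delta$ be an essentially square-integrable representation of $\GL_d(F_v)$, with $v$ archimedean.
We claim that $\Theta_\delta^*$ is either zero or a multiple of the character of a representation $\delta^*$ of $H_{d,v}$ with $\xi_{\delta^*}=\xi_\delta$.
By \eqref{eq: lift}, it is zero unless $\delta$ is trivial on the scalars $\mu_n$. Assume that this is the case. If $d=1$, we take $\delta^*(x^*)=\delta(x)$.

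There remains the case $F_v=\R$, $n=d=2$. Up to a twist, $\delta$ is the discrete series $D_l$ of lowest weight $l+1$, with $l$ odd.
The function $\abs D^{\frac12}\Theta_\delta$ equals $-2\sin(l\abs\varphi)$ at the rotation by $\varphi\in(-\pi,\pi)$.
It equals $2e^{-l\abs t}$ at $\pm\diag(e^t,e^{-t})$, and it vanishes in negative determinant.
By continuity, $u=1$ on the rotations with $\abs\varphi<\pi/2$.
Thus, on the corresponding one-parameter subgroups of the cover, $\abs D^{\frac12}\Theta^*_\delta$ equals $-\sin(l\abs\varphi/2)$ for $\abs\varphi<\pi$, and $e^{-l\abs t/2}$.
It vanishes over $-\diag(e^t,e^{-t})$.
This is half the character of the sum of the two discrete series of the double cover of $\SL_2(\R)$ with extreme weights $\pm(1+l/2)$. The claim follows.

Let $\bas\pi=\delta_1\times\dots\times\delta_k$. By \eqref{eq: descent}, $\Theta^*_{\bas\pi}$ is either zero or a multiple of the character of the representation induced from $\otimes\delta_i^*$.
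This is compatible with twisting the $\delta_i$ by powers of $\abs\det$.
Hence, $\bas\pi\mapsto\Theta^*_{\bas\pi}(f)$ is a linear form on the Grothendieck group of $\bas G_{r,\infty}$
that is a Paley--Wiener function on each series of twists and vanishes on all but finitely many series.
By the trace Paley--Wiener theorem \cite{CD}, it is given by $\tr\bas\pi(\bas f)$ for a $K_\infty$-finite test function $\bas f$. Moreover,
\[
\Theta^*_{\bas\pi}(\alpha f)=\alpha(\xi_{\bas\pi})\Theta^*_{\bas\pi}(f)=\tr\bas\pi(\alpha\bas f).
\]
Thus, the bounded class function $\Phi(x^*,\alpha f)-\Phi(x,\alpha\bas f)$ is orthogonal to all normalized tempered characters.

We show that it vanishes on each maximal torus $\bas T$, by descending induction on the split rank.
Let $\bas M$ be the Levi subgroup in which $\bas T$ is elliptic.
By the induction hypothesis, only $\bas T$ contributes to the pairing with a representation induced from a discrete series of $\bas M$.
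The normalized characters of these discrete series form a complete system among the functions on $\bas T$ that are invariant under the Weyl group of $\bas T$ in $\bas M$.
The proposition follows.
\end{proof}

\section{A trace identity}\label{sec: trace}

\subsection{Statement}

Let $S$ be a finite set of places, containing the archimedean ones and those dividing $n\cdot r!$, such that the ring of $S$-integers is principal.
Fix $\xi\in\mathfrak h_\C^*/W_\infty$ and Satake parameters $\psi_v$ for all $v\notin S$.
Let $\Pi$ be the multiset of irreducible summands $\pi$ of $\Aut_r$ such that $\xi_\pi=\xi$ and $\pi_v$ is spherical with parameter $\psi_v$ for all $v\notin S$.
Define $\bas\Pi$ in the same way for the linear group.

\begin{theorem}\label{thm: trace}
Assume that $\psi$ does not occur in the continuous spectrum of $G_r$ or of $\bas G_r$.
Let $f_S$ and $\bas f_S$ be $K_\infty$-finite factorizable test functions that match at each place, with $f_S$ supported in $H_{r,S}$. Then,
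\[
\sum_{\pi\in\Pi}\tr\pi_S(f_S)=\sum_{\bas\pi\in\bas\Pi}\tr\bas\pi_S(\bas f_S).
\]
\end{theorem}

Both sums have finitely many nonzero terms. The proof occupies the rest of this section.
We may assume that $\Pi$ or $\bas\Pi$ is nonempty. In particular, each $\psi_v$ is stable under $y\mapsto\bar y^{-1}$.

We treat the two groups simultaneously, and a family may belong to either of them.
Fix a level at the finite places of $S$ and a finite set of $K_\infty$-types that accommodate $f_S$ and $\bas f_S$.
We only consider the families that contain vectors of this level and type.

For $v\notin S$, let $y_v\in(\C^\times)^r$ be an ordering of $\psi_v$ by decreasing absolute value.
For a finite set $\Sigma$ of places outside $S$, let
\[
\mathcal R_\Sigma=\mathcal E\otimes\bigotimes_{v\in\Sigma}\C[\Lambda^+].
\]
We view it as an algebra of functions on $\mathfrak h_\C^*/W_\infty\times\prod_{v\in\Sigma}(\C^\times)^r$. This space contains the point $z=(\xi,(y_v)_{v\in\Sigma})$.
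Let $\mathcal L\subset L^2(A\Gamma_r\bs G_r)$ be the subspace of vectors of our level and type
that are fixed by $\Iw_v$ for $v\in\Sigma$ and by $K_v$ for $v\notin S\cup\Sigma$. A \emph{$\Sigma$-family} is one that contains such vectors.
The algebra $\mathcal R_\Sigma$ acts on these vectors through the infinitesimal character and the operators $\theta_\lambda$. It also acts on the test function
\[
f=f_S\otimes\bigotimes_{v\in\Sigma}e_{\Iw_v}\otimes\bigotimes_{v\notin S\cup\Sigma}e_{K_v}.
\]
If $R$ is the regular representation, then $R(hf)=hR(f)$ for $h\in\mathcal R_\Sigma$, and $h$ commutes with $R(f)$.

\subsection{Two lemmas on families}

We say that a $\Sigma$-family \emph{passes through $z$} if for some complex $\nu$, the representation $I(\rho,\nu)$ has $\xi_{I(\rho,\nu)}=\xi$ and has the weight $y_v$ at every $v\in\Sigma$.
The next lemma is a variant of the construction of \cite{LV,BLZZ}.

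\begin{lemma}\label{lem: kill}
If a $\Sigma$-family does not pass through $z$, then it is annihilated by some $p\in\mathcal R_\Sigma$ with $p(z)\ne0$.
\end{lemma}

\begin{proof}
By the geometric lemma, the tuples of weights of $I(\rho,\nu)$ at $\Sigma$ are given by finitely many functions $y^{(j)}(\nu)$.
Each of their coordinates is a constant times some $q_v^{-\nu_i}$.
Let $\ell:\mathfrak h_\C^*\rightarrow\mathfrak a_{\beta,\C}$ be the orthogonal projection, and put
\[
z_j(\eta)=\bigl(\xi_\rho+\ell(\eta),\,y^{(j)}(\ell(\eta))\bigr),\qquad\eta\in\mathfrak h_\C^*.
\]
By assumption, $z_j(w\xi)\ne z$ for all $j$ and all $w\in W_\infty$.
Choose $b\in\mathcal R_\Sigma$, polynomial in the first variable, that separates $z$ from these finitely many points. Let
\[
p_0(\eta,y)=\prod_{w\in W_\infty}\prod_j\bigl(b(\eta,y)-b(z_j(w\eta))\bigr).
\]
As a function of $\eta$, this is a $W_\infty$-invariant exponential polynomial with real frequencies. Hence, $p_0\in\mathcal R_\Sigma$.
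We have $p_0(z)\ne0$, while $p_0(\xi_\rho+\nu,y^{(j)}(\nu))=0$ for all $\nu$ and $j$.
Multiply $p_0$ by a regular $\theta_\lambda$ at each place of $\Sigma$.
The result is nilpotent on the vectors of our level and type in $I(\rho,\nu)$. Their dimension is independent of $\nu$, so a fixed power will do.
\end{proof}

A family is \emph{resonant} if it is spherical outside $S$ and if for some complex $\nu$ we have $\xi_{I(\rho,\nu)}=\xi$ and $I(\rho,\nu)$ has parameter $\psi_v$ at every $v\notin S$.
There are finitely many resonant families, since $\norm{\xi_\rho}\le\norm\xi$.
Those with $\beta=(r)$ are elements of $\Pi$ or $\bas\Pi$.

Fix a place $v_0\notin S$ and a regular $\lambda\in\Lambda^+$ with $\sum\lambda_i$ prime to $r$. Thus,
\begin{equation}\label{eq: generic}
r\sum_{i\in J}\lambda_i\ne\abs J\sum_{i=1}^r\lambda_i\quad\text{for every nonempty }J\subsetneq\{1,\dots,r\}.
\end{equation}
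Let $\theta=\theta_\lambda/y_{v_0}^\lambda$ at the place $v_0$.

\begin{lemma}\label{lem: convex}
On a resonant family with $\beta\ne(r)$ we have $\norm{\theta^m}\rightarrow0$ as $m\rightarrow\infty$, uniformly in $\nu\in\mathrm i\mathfrak a_\beta$.
\end{lemma}

\begin{proof}
Let $e\in\R^r$ consist of the logarithms, to the base $q_{v_0}$, of the absolute values of the Satake parameter of $\rho_{v_0}$.
Define $e_0$ in the same way from $y_{v_0}$. Up to permutation, both vectors are equal to their negatives.
Let $\nu_0\in\R^r$ be the real part of a point at which the family has parameter $\psi$. By the assumption of the theorem, $\nu_0\ne0$.

The vector $e-\nu_0$ is a permutation of $e_0$. Since $\rho$ is unitary, $-e$ is obtained from $e$ by a permutation within the blocks.
Hence, $e+\nu_0$ is a permutation of $-(e-\nu_0)$, and therefore of $e_0$.
Thus, every permutation of $e$ is the midpoint of two distinct permutations of $e_0$.
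Since $\lambda$ is regular, $e_0$ is the only point of its orbit at which $\sprod\lambda\cdot$ is maximal.
It follows that the spectral radius of $\theta$ on $I(\rho_{v_0},\nu)^\Iw$ is less than one for all imaginary $\nu$.
These operators form a compact set of matrices, and the lemma follows.
\end{proof}

\subsection{The test functions}

The kernel of $R(\phi)$ is
\[
\mathcal K_\phi(x,y)=\sum_{\gamma\in\Gamma_r}\int_A\phi(x^{-1}a\gamma y)\ da.
\]
Fix a Siegel set that covers $\mathcal X=A\Gamma_r\bs\bas G_r$.
Let $\mathcal X_T\subset\mathcal X$ be the compact image of the part on which the logarithms of all the simple roots are at most $T$.

Let $\mathcal L^0\subset\mathcal L$ be the finite-dimensional subspace coming from $\Pi$.
Let $P$ be the operator that projects $\mathcal L^0$ onto its generalized eigenspace for the point $z$, and is zero on the orthogonal complement of $\mathcal L^0$.
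By Lemma \ref{lem: top},
\begin{equation}\label{eq: proj}
\tr(PR(f))=m_\Sigma\sum_{\pi\in\Pi}\tr\pi_S(f_S),
\end{equation}
where the positive integer $m_\Sigma$ is the same for both groups.

\begin{proposition}\label{prop: test}
There are a set $\Sigma\ni v_0$ and a sequence $h_N\in\mathcal R_\Sigma$ such that the following hold for both groups.
\begin{enumerate}
\item At every place of $\Sigma$, only regular elements of $\Lambda^+$ occur in $h_N$.
\item As operators on $\mathcal L$, $\norm{h_N-P}$ tends to zero exponentially in $N$.
\item For large $N$, every $\gamma$ that contributes to $\mathcal K_{h_Nf}(x,x)$ is elliptic and $n$-regular, and $\mathcal K_{h_Nf}(x,x)$ is supported in $\mathcal X_{N^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The order of the following choices matters.

First, let $\mu\in\mathcal E$ be the transform of a smooth function, with $\mu(\xi)=1$.
By \S\ref{sec: mult}, $\mu(\xi_\pi)$ is bounded and rapidly decreasing on the unitary representations with our $K_\infty$-types.

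Next, let $t=\mu\theta^m$, where $m$ is large compared with the support of $\mu$, in a sense specified below. Note that $t(z)=1$.
By Lemma \ref{lem: convex}, we may also assume that $\norm t\le\frac12$ on every resonant family with $\beta\ne(r)$.
The operator $\theta^m$ is uniformly bounded on unitary representations.
Hence, there is a constant $C$, independent of $\Sigma$, such that $\norm t\le\frac12$ on every family with $\norm{\xi_\rho}>C$.

We now choose $\Sigma$. Consider the finitely many non-resonant families that are spherical outside $S$ and satisfy $\norm{\xi_\rho}\le C$.
Each of them has finitely many complex points with infinitesimal character $\xi$.
For each such point, choose a place outside $S$ at which the parameter differs from $\psi_v$. Let $\Sigma$ consist of these places and $v_0$.
None of these families passes through $z$.
Nor does a $\Sigma$-family that is not spherical at some $v\in\Sigma$, because by Lemma \ref{lem: top} it never has the weight $y_v$.

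By Lemma \ref{lem: kill}, there is $p\in\mathcal R_\Sigma$ with $p(z)\ne0$ that annihilates all the (finitely many) non-resonant $\Sigma$-families with $\norm{\xi_\rho}\le C$.
We multiply $p$ by $\mu$, which makes all its multiples bounded, and by a regular $\theta_\lambda$ at each place of $\Sigma$.
The image of $\mathcal R_\Sigma$ in the endomorphisms of $\mathcal L^0\oplus\bas{\mathcal L}^0$ is a finite product of local algebras, and $p$ is invertible in the factor at $z$.
After replacing $p$ by a multiple, we may therefore assume that it acts there as $P\oplus\bas P$.
Choose $e$ such that $(t-1)^e$ annihilates the image of this projection, and put
\[
h_N=p\,t^N\sum_{j<e}\binom{-N}j(t-1)^j.
\]
The first property is clear. On $\mathcal L^0$ we have $h_N=P$.
On every other family, either $p=0$ or $\norm t\le\frac12$. Hence, $\norm{h_N-P}\ll N^e2^{-N}$.

Suppose that $x^{-1}a\gamma x$ lies in the support of $h_Nf$.
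Up to the factor $n$ in the case of the cover, the valuations of the eigenvalues of $\gamma$ at $v_0$ are the coordinates of a regular vector $Nm\lambda+O(1)$.
In particular, $\gamma$ is $n$-regular. Suppose that $\gamma$ preserves a subspace $V\subset F^r$ of dimension $0<j<r$, and let
\[
\eta=\det(\gamma\vert_V)^r\det(\gamma)^{-j}\in F^\times.
\]
By \eqref{eq: generic}, the valuation of $\eta$ at $v_0$ is at least $Nm-O(1)$ in absolute value.
The other finite places contribute $O(1)$ to $\sum_v\log\abs\eta_v$, since the support there lies in a fixed compact set.
The archimedean places contribute at most $C_\mu N+O(1)$, where $C_\mu$ depends only on $\mu$.
We require that $m\log q_{v_0}>C_\mu$. For large $N$, this contradicts the product formula. Thus, $\gamma$ is elliptic.

Finally, let $x$ be in the Siegel set, and suppose that the logarithm of its $j$-th simple root exceeds $N^2$.
Let $\omega$ be the exterior product of the first $j$ basis vectors.
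If $\omega'\in\wedge^jF^r$ is not proportional to $\omega$, then the height of $x^{-1}\omega'$ is $\gg e^{N^2}$ times that of $x^{-1}\omega$.
On the other hand, $x^{-1}\gamma x$ has norm $e^{O(N)}$. For large $N$, it follows that $\gamma\omega$ is proportional to $\omega$, which is impossible for elliptic $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: trace}}

Let $J_N=\int_{\mathcal X}\mathcal K_{h_Nf}(x,x)\,dx$, and define $\bas J_N$ similarly. We first show that
\begin{equation}\label{eq: limit}
\lim_{N\rightarrow\infty}J_N=\tr(PR(f)).
\end{equation}
Let $1_T$ be multiplication by the characteristic function of $\mathcal X_T$.
For a continuous compactly supported function $g$, we have the standard estimate $\mathcal K_{\abs g}(x,x)\ll\delta_B(x)$ on the Siegel set (cf.\ \cite[I.2.4]{MW95}).
The Haar measure carries the factor $\delta_B^{-1}$, so the integral over $\mathcal X_T$ is $O(T^{r-1})$.
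Apply this to the convolutions of $\abs g$ with its adjoint. We get that the squared Hilbert--Schmidt norms of $1_TR(g)$ and $R(g)1_T$ are $O(T^{r-1})$.

Using a parametrix for a high power of a $K_\infty$-invariant elliptic operator, write $f=f_1*g_1+f_2*g_2$.
Here, the $g_i$ are continuous and compactly supported, and the $f_i$ have the same form, level and $K_\infty$-types as $f$.
Extend $h_N-P$ by zero on the orthogonal complement of $\mathcal L$. It commutes with $R(f_i)$. Therefore,
\[
\abs{\tr(1_T(h_N-P)R(f)1_T)}\le\sum_i\abs{\tr(1_TR(f_i)(h_N-P)R(g_i)1_T)}\ll T^{r-1}\norm{h_N-P}.
\]
Take $T=N^2$. By Proposition \ref{prop: test}, the right-hand side tends to zero and $\tr(1_TR(h_Nf)1_T)=J_N$ for large $N$.
Since $P$ has finite rank, \eqref{eq: limit} follows. The same applies to $\bas J_N$.

By \eqref{eq: proj}, it remains to show that $J_N=\bas J_N$ for large $N$. Unfolding gives
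\[
J_N=\sum_\delta\int_{AE^\times\bs\bas G_r}\int_A(h_Nf)(x^{-1}a\delta x)\ da\ dx,
\]
where $\delta$ ranges over the regular elliptic classes of $\Gamma_r$ and $E=F[\delta]$.
Suppose that $\delta$ contributes. Then $\det\delta$ is an $n$-th power at the places of $S$, and its valuation is divisible by $n$ elsewhere.
The abelian extension $F(\sqrt[n]{\det\delta})$ is unramified and split at $S$. By our assumption on $S$, it is trivial.
Next, the integral over $AE^\times\bs\A_E^\times$ vanishes unless the character $[\delta,\cdot]$ is trivial.
By \eqref{eq: comm}, this means that $\delta$ is an $n$-th power in every completion of $E$. Since $\mu_n\subset E$, it is an $n$-th power in $E$.

Such a $\delta$ has exactly $n$ roots $\gamma$ of order $n$ in $\Gamma_r$, that is, solutions of $\gamma^n=\delta$.
They are pairwise non-conjugate, since an element conjugating one to another lies in $E^\times$.
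Replacing $a$ by $a^n$ produces a factor $n$. By Lemma \ref{lem: star}, we obtain
\[
J_N=\sum_\gamma\operatorname{vol}(AE^\times\bs\A_E^\times)\int_A\int_{\A_E^\times\bs\bas G_r}(h_Nf)(x^{-1}(a\gamma)^*x)\ dx\ da,
\]
where $\gamma$ ranges over the elliptic $n$-regular classes.
The number $\bas J_N$ is given by the same expression, with $h_N\bas f$ and $a\gamma$ in place of $h_Nf$ and $(a\gamma)^*$.
The two agree term by term, by Propositions \ref{prop: finite} and \ref{prop: arch} and the product formula for $D$. \qed

\section{Metaplectic tensor product}\label{sec: mtp}

\subsection{Saturated modules}

Let $X$ be the group of Hecke characters $\chi$ with $\chi^n=1$, viewed as functions on $G_r$ via the determinant. Their common kernel is
\[
G_r^+=\{g\in G_r\mid\det g\in F^\times\A^{\times n}\}.
\]
By \eqref{eq: blocks} and the reciprocity law, the blocks $G_{r_i}^+$ commute in $G_\beta$. Let $G_\beta^+$ be their product.

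By a \emph{module} on $G_\beta$ we mean a space of smooth, genuine, $K$-finite functions that is stable under the right action of the Lie algebra, of $K_\infty$, and of the finite adelic group.
It is \emph{saturated} if it is stable under multiplication by $X^k$. Let $V^+$ be the space of restrictions of $V$ to $G_\beta^+$.

If $J$ is a compact open subgroup of the finite adelic group, then $G_\beta^+J$ is open of finite index.
Its cosets have finite adelic representatives, and their characteristic functions are linear combinations of elements of $X^k$.
Hence, a smooth $K$-finite function $\phi$ lies in a saturated module $V$ if and only if
\begin{equation}\label{eq: plus}
\phi(\cdot\,g)\vert_{G_\beta^+}\in V^+\quad\text{for all finite adelic }g.
\end{equation}

\begin{definition}
For saturated modules $V_i$ on $G_{r_i}$, let $V_1\boxtimes\dots\boxtimes V_k$ be the space of smooth $K$-finite functions on $G_\beta$
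that satisfy \eqref{eq: plus} with $V_1^+\otimes\dots\otimes V_k^+$ in place of $V^+$.
\end{definition}

\begin{lemma}\label{lem: mtp}\
\begin{enumerate}
\item The space $\boxtimes V_i$ is a saturated module and $(\boxtimes V_i)^+=\otimes V_i^+$. The product is associative and multiadditive.
Morphisms $T_i$ that commute with $X$ induce a morphism $\boxtimes T_i$ with image $\boxtimes T_i(V_i)$.
\item Conjugation by a block permutation matrix in $\Gamma_r$ permutes the factors.
\item We have $\Aut_\beta=\boxtimes\Aut_{r_i}$, and similarly for cusp forms. The forms in $\boxtimes\Aut(\psi_i)$ have parameter $(\psi_1,\dots,\psi_k)$.
\item Consider pairings between $V_i$ and $V_i'$ given by invariant integrals over $Q_i\bs G_{r_i}$ with $Q_i\le G_{r_i}^+$.
If $V_i\perp V_i'$ for some $i$, then $\boxtimes V_i\perp\boxtimes V_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\otimes V_i^+$ is right invariant under $J\cap G_\beta^+$ for small $J$.
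Extend it to $G_\beta^+J$ by invariance, and then by zero. The result lies in $\boxtimes V_i$.
A morphism that commutes with $X$ commutes with the characteristic function of $G_{r_i}^+J$, so it descends to $V_i^+$.
The first part follows, since a saturated module $V$ is determined by $V^+$.

Conjugating a block embedding gives another block embedding, up to a homomorphism $\bas G_{r_i}\rightarrow\mu_n$.
This homomorphism is trivial on $\Gamma_{r_i}$, and hence on $G_{r_i}^+$. This proves the second part.

The restriction of a form in $\Aut_\beta$ is a square-integrable automorphic form on $G_\beta^+$.
By Harish-Chandra's finiteness theorem, it is a finite sum of products of such forms on the blocks, and these extend as above.
The operator $e_Kt_\lambda e_K$ acts on spherical vectors as $e_{K\cap H}t_\lambda$, where $H=\prod H_{r_i,v}$,
because $K=(K\cap H)T(\ordr)$ and $T(\ordr)$ commutes with $t_\lambda$. Hence, it acts block by block. This proves the third part.

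Finally, the pairings are finite sums of integrals over $G^+$-cosets. Thus, two saturated modules are orthogonal if and only if their restrictions to $G^+$ are.
\end{proof}

Constant terms, Eisenstein series and intertwining operators only involve left translations by elements of $G^+$.
Therefore, when they are taken inside $G_\beta$, they are the $\boxtimes$-products of the corresponding maps on the blocks.

The following is a global counterpart of \cite[Remark 4.4]{KLZ}.

\begin{lemma}\label{lem: minimal}
A minimal nonzero saturated submodule $V$ of $\Aut_r$ is the direct sum of irreducible modules with distinct central characters. They form a single $X$-orbit.
\end{lemma}

\begin{proof}
If $\pi\subset V$ is irreducible, then $V=\sum_{\chi\in X}\chi\pi$.
It suffices to show that if $\chi$ is trivial on the center of $G_r$, then $\chi\pi=\pi$ as spaces of functions.
Let $d=\gcd(n,rc'-1)$, which is prime to $r$. The center contains the preimage of the scalars $\A^{\times n/d}$.
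Hence, $\chi^{rn/d}=1$, and therefore $\chi^{n/d}=1$.
By class field theory, $\chi=(a,\cdot)$ with $a\in F^{\times d}$. Thus, $\chi=(z,\cdot)^{rc'-1}$ for some $z\in F^\times$.
By \eqref{eq: comm}, multiplication by $\chi$ is right translation by the rational scalar $z^{\pm1}$, which preserves $\pi$.
\end{proof}

\subsection{A weak lift}

\begin{proposition}\label{prop: weak}
Every discrete parameter of $G_r$ is of Arthur type.
Every parameter in the continuous spectrum of $G_r$ or of $\bas G_r$ is a sum of at least two segments.
\end{proposition}

\begin{proof}
We use induction on $r$. The second assertion follows from the first in smaller rank, by Lemma \ref{lem: mtp}, and from \cite{MW89} in the linear case.
Suppose that an irreducible $\pi\subset\Aut_r$ has a parameter $\psi$ that is not of Arthur type.
For large $S$ and $\xi=\xi_\pi$, Theorem \ref{thm: trace} applies, with $\pi\in\Pi$ and $\bas\Pi$ empty.
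At the finite places of $S$ take $f_v=e_{J_v}$, with $J_v\le H_{r,v}$ small.
At the archimedean places take $f_v=g_v*g_v^*$, where $g_v$ is $K_v$-finite, supported in $H_{r,v}$, and $\pi_v(g_v)\ne0$.
These functions have matches by \S\ref{sec: transfer}.
All the traces on the left-hand side are nonnegative and one of them is positive. This is a contradiction.
\end{proof}

\section{Segments and residues of Eisenstein series}\label{sec: seg}

\subsection{The cuspidal case}

For saturated $V_i\subset\Aut_{r_i}$, let $I(V_1,\dots,V_k)$ be the space induced from $\boxtimes V_i$.
Let $E(\phi,s)$ and $M(w,s)$ be the Eisenstein series and the intertwining operators for the twist $\prod\abs{\det g_i}^{s_i/n}$.
If $k=2$, we write $s$ for $s_1-s_2$. By Lemma \ref{lem: mtp}, we then have
\[
M(s):I(V,V')\rightarrow I(V',V).
\]

\begin{lemma}\label{lem: pole}
Let $V\subset\Aut(\psi)$ and $V'\subset\Aut(\psi')$ be nonzero and saturated, where $\psi=\boxplus(\sigma_i,b_i)$ and $\psi'=\boxplus(\sigma'_j,b'_j)$.
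Let $b=\max b_i$ and $b'=\max b'_j$. Then the order of the pole of $M(s)$ on $I(V,V')$ at $s=\frac{b+b'}2$ is at least
\[
\#\{(i,j)\mid b_i=b,\ b'_j=b',\ \sigma_i\simeq\sigma'_j\}.
\]
\end{lemma}

\begin{proof}
Restrict to the space induced from an irreducible submodule of $V\boxtimes V'$, and to vectors that are spherical outside a large set $S$.
By the Gindikin--Karpelevich formula \cite[\S I.2]{KP84},
\[
M(s)=\frac{L^S(s,\psi\times\psi'^\vee)}{L^S(s+1,\psi\times\psi'^\vee)}\,M_S(s).
\]
The local operator $M_S(s)$ does not vanish at any point, as one sees on sections supported in the big cell.
The numerator is the product of $L^S(s+x-x',\sigma\times\sigma'^\vee)$ over the constituents $\sigma[x]$ of $\psi$ and $\sigma'[x']$ of $\psi'$.
At our point, all the arguments are real and at least $1$, and those in the denominator are at least $2$.
These functions do not vanish on $[1,\infty)$. Their only pole there is a simple one at $1$, which occurs when $\sigma\simeq\sigma'$ \cite{JS,Sha}.
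\end{proof}

\begin{proposition}\label{prop: cusp}\
\begin{enumerate}
\item Every cuspidal parameter is a segment.
\item For each $\sigma$, there is at most one $a$ such that $(\sigma,a)$ is cuspidal.
\item If $\tau$ is the module of cusp forms in $\Aut(\sigma,a)$, then $M(s)$ is holomorphic on $I(\tau,\tau)$ for $\Re s>a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau\ne0$ be the module of cusp forms in $\Aut(\psi)$. By Proposition \ref{prop: weak}, $\psi=\boxplus(\sigma_i,b_i)$.
By Lemma \ref{lem: pole} and (A2), the maximum $b$ of the $b_i$ is attained once, say at $i=1$, and $M(s)$ has a pole on $I(\tau,\tau)$ at $s=b$.
Thus, $\psi[b/2]\boxplus\psi[-b/2]$ is discrete, and hence of Arthur type.
It has no constituent of exponent $0$ and exactly one of exponent $\frac12$.
By \eqref{eq: count}, it is the segment $(\sigma_1,2b)$. Hence, $\psi=(\sigma_1,b)$.

If $(\sigma,a)$ and $(\sigma,a')$ are cuspidal, we may twist $\sigma$ to be trivial on $A$. Lemma \ref{lem: pole} gives a pole, so the ranks are equal by (A2).
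Finally, a pole at $s>a$ would give a discrete parameter all of whose exponents exceed $\frac12$ in absolute value. This contradicts \eqref{eq: count}.
\end{proof}

\subsection{The discrete case}

A \emph{letter} is a parameter $(\sigma,a)[x]$, with $(\sigma,a)$ cuspidal and $x$ real.
A \emph{word} $w$ is a sequence of letters, and $\psi(w)$ is their sum.
The constant term of an automorphic form along $P_\beta$ is a finite sum of generalized eigenvectors for the Hecke operators of $G_\beta$ at almost all places.
We call them its \emph{components}. A component with a nonzero cuspidal projection has a word as its parameter. These are the \emph{words of the form}.

The \emph{polygon} of a word starts at the origin. It has one edge for each letter $(\sigma,a)[x]$, with slope $x$ and with width equal to the rank of the letter.
The word is \emph{negative} if all the interior vertices lie strictly below the chord that joins the endpoints.
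By \S\ref{sec: forms}, Langlands's criterion reads as follows.
A component along $P_\gamma$ is square-integrable on $G_\gamma$, up to exponential polynomials on $A_\gamma$,
if and only if each of its words is negative in each block of $\gamma$.

\begin{proposition}\label{prop: disc}
Suppose that $\Aut(\psi)\ne0$. Then $\psi=(\sigma,ka)$ for a cuspidal segment $(\sigma,a)$ and some $k\ge1$. The only word of $\Aut(\psi)$ is
\[
\bigl((\sigma,a)[\tfrac{1-k}2a],\,(\sigma,a)[\tfrac{3-k}2a],\,\dots,\,(\sigma,a)[\tfrac{k-1}2a]\bigr).
\]
Moreover, $\Aut(\sigma,(k+1)a)\ne0$.
\end{proposition}

\begin{proof}
We use induction on the rank. Let $\mathcal W$ be the finite set of words of $\Aut(\psi)$. They are all negative.
By Proposition \ref{prop: cusp}, a letter is not a sum of two or more letters.
Thus, if $\psi$ is cuspidal, everything follows from that proposition and its proof. Assume that it is not.

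Let $\ell$ be the last letter of some word in $\mathcal W$.
For each $w$ with $w\ell\in\mathcal W$, consider the least concave majorant of the polygon of $w$.
Choose $w$ so that the integral of this majorant is maximal and, subject to this, so that it contains as many vertices of the polygon as possible.
Cut $w$ at these vertices, writing $w=w_1\cdots w_l$. The slopes of the chords satisfy
\[
0>z_1\ge\dots\ge z_l,
\]
where the first inequality holds because $w\ell$ is negative.
Suppose that $w_1'\cdots w_l'\ell\in\mathcal W$ with $\psi(w_j')=\psi(w_j)$ for all $j$.
The polygon of $w_1'\cdots w_l'$ passes through all the cut points. By maximality, it has the same majorant and touches it at no other vertex.
Thus, each $w_j'$ is negative. By Langlands's criterion, the component with parameter $(\psi(w_1),\dots,\psi(w_l),\ell)$ is square-integrable.
In particular, $\psi(w_j)=\psi_j[z_j]$ with $\psi_j$ discrete.

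Let $\sigma$ occur in $\psi$, with largest exponent $x_0$. Its smallest exponent is $-x_0$.
If $\sigma[x_0]$ were a constituent of $\psi_j[z_j]$, then by Proposition \ref{prop: weak} so would be $\sigma[2z_j-x_0]$, which is impossible.
Hence, $\sigma[x_0]$ occurs only in $\ell$. It follows that only one $\sigma$ occurs, so that it is trivial on $A$, and that
\[
\psi=(\sigma,b)\boxplus\psi',\qquad b=2x_0+1,
\]
where $\psi'$ is a sum of shorter segments. Since $\ell$ was arbitrary, every word in $\mathcal W$ ends with $(\sigma,a)[\frac{b-a}2]$,
and all its other letters are $(\sigma,a)[x]$ with $x<\frac{b-a}2$.

Let $\tau=\Aut(\sigma,a)$. Consider $E(\phi,(s,0))$ for $\phi\in I(\tau,\Aut(\psi))$, near $s_0=\frac{a+b}2$.
By the formula for the constant term \cite[II.1.7]{MW95}, its cuspidal components are obtained from those of $\phi$ by moving the letter $(\sigma,a)[s]$ past an initial part of a word in $\mathcal W$.
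The operator that does this is a product of rank one operators $M(s-x)$ on $I(\tau,\tau)$, or a derivative of such a product if polynomial factors are present.
By Proposition \ref{prop: cusp}, it is holomorphic at $s_0$ unless the last letter is crossed.
The terms in which it is crossed are the cuspidal components of $M(s)\phi$. By Lemma \ref{lem: pole}, they have a pole for some $\phi$.

The leading Laurent coefficient of the Eisenstein series is therefore a nonzero automorphic form whose words are of the form $w\cdot(\sigma,a)[s_0]$ with $w\in\mathcal W$.
They are negative, since $s_0>0$. Thus, a real twist of its parameter
\[
(\sigma,a+b)[a/2]\boxplus\psi'
\]
is discrete, and hence of Arthur type. Its extreme exponents are $-x_0$ and $x_0+a$, so it is symmetric about $a/2$.
Then $\psi'$ is symmetric about both $0$ and $a/2$, and therefore empty. We conclude that $\psi=(\sigma,b)$ and $\Aut(\sigma,a+b)\ne0$.

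The letters of any word now partition the interval of exponents of $\psi$. Hence, $b=ka$, and the letters are as stated, up to order.
By the induction hypothesis, the $\psi(w_j)$ are disjoint subintervals.
The first has the largest center, so it contains the exponent $x_0-a$.
Since $z_1<0$, it also contains an exponent smaller than $a-x_0$, and hence the whole lowest letter.
Thus, $l=1$. The order of the letters follows from the induction hypothesis for $\psi_1$.
\end{proof}

\subsection{Irreducibility}

Fix a cuspidal segment $(\sigma,a)$ with $\sigma$ trivial on $A$. Let $V_k=\Aut(\sigma,ka)$ and $\tau=V_1$.
By Proposition \ref{prop: disc}, $\tau$ consists of cusp forms and $V_k\ne0$ for all $k$.
Also, the only pole of $M(s)$ on $I(\tau,\tau)$ in $\Re s>0$ is at $s=a$, since the parameter of the residue must be a segment.

Let $I_k=I(\tau,\dots,\tau)$, with $k$ factors and with its usual inner product. Let $\Lambda_k=a(\frac{k-1}2,\dots,\frac{1-k}2)$, and let $w_0$ be the longest permutation.
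On the hyperplane $\sum s_i=0$, put
\[
M_k=\lim_{s\rightarrow\Lambda_k}\prod_{i<k}(s_i-s_{i+1}-a)\,M(w_0,s),\qquad
E_k=\lim_{s\rightarrow\Lambda_k}\prod_{i<k}(s_i-s_{i+1}-a)\,E(\cdot,s).
\]
For $w\ne w_0$ the corresponding limit of $M(w,s)$ is zero. By (A1), $E_k$ exists and maps $I_k$ to $V_k$.
We have $C_kE_k=M_k$, where $C_k$ is the constant term along the parabolic subgroup from which $I_k$ is induced. The map $C_k$ is injective on $V_k$.

The next lemma is proved by Langlands's shift of contours (cf.\ \cite{Jac}).

\begin{lemma}\label{lem: positive}
The operator $M_k$ is positive semidefinite, and $E_k(I_k)=V_k$.
\end{lemma}

\begin{proof}
Let $Q(s)=\sum s_i^2-\norm{\Lambda_k}^2$. Let $\Psi$ be a polynomial with values in $I_k$.
For $t>0$, let $\vartheta_t$ be the pseudo-Eisenstein series attached to $e^{tQ}\Psi$. By \cite[II.2.1]{MW95},
\[
\norm{\vartheta_t}^2=\int_{\Re s\gg0}e^{2tQ(s)}\sum_w\sprod{M(w,s)\Psi(s)}{\Psi(-w\bar s)}\ \abs{ds}.
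\]
Fix $0<\varepsilon<a/2$. By (A2), we may move the contour to $\Re(s_i-s_{i+1})=a+\varepsilon$, and then move each of these coordinates in turn to $a-\varepsilon$.
The only singularities that we cross are the simple poles $s_i-s_{i+1}=a$.
Apart from the full residue, every resulting term is an integral over a contour on which $\norm{\Re s}<\norm{\Lambda_k}$. Such a term tends to zero as $t\rightarrow\infty$. Hence,
\[
\lim_{t\rightarrow\infty}\norm{\vartheta_t}^2=\kappa\sprod{M_k\Psi(\Lambda_k)}{\Psi(\Lambda_k)}
\]
for some constant $\kappa>0$. This proves the first assertion.

Let $\phi\in V_k$. By Proposition \ref{prop: disc}, its constant term has the single exponent $-\Lambda_k$, a priori with polynomial coefficients.
Unfolding gives $\sprod{\vartheta_t}\phi=\mathcal D(e^{tQ}\Psi)$, where $\mathcal D$ is the combination of derivatives at $\Lambda_k$ defined by $C_k\phi$.
This is a polynomial in $t$. If $M_k\Psi(\Lambda_k)=0$, then it tends to zero, so it vanishes identically, and $\mathcal D(\Psi)=0$.
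Thus, $\mathcal D$ involves no derivatives, and $C_k\phi$ is an element of $I_k$ that is orthogonal to the kernel of $M_k$.
By fixing $K$-types and infinitesimal characters, we decompose $I_k$ into an orthogonal sum of finite-dimensional $M_k$-stable subspaces.
Hence, $C_k\phi$ lies in the image of $M_k$, and $\phi\in E_k(I_k)$.
\end{proof}

\begin{proposition}\label{prop: irred}
The module $V_k$ is a minimal nonzero saturated module.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: positive}, the form $\sprod{M_k\cdot}\cdot$ descends to an inner product on $V_k$. It is invariant under the group and under $X$.
Suppose that $0\ne V'\subsetneq V_k$ is saturated. Its orthogonal complement $V''$ is saturated.
It is nonzero, since the subspaces with a given $K$-type and infinitesimal character are finite-dimensional.
Let $I'$ and $I''$ be the preimages of $V'$ and $V''$ in $I_k$, viewed as modules via the twist by $\Lambda_k$. Then $\sprod{C_kV''}{I'}=0$.

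Let $b=ka$, so that $\Lambda_{2k}=(\Lambda_k+\frac b2,\Lambda_k-\frac b2)$.
Induction in stages identifies $I_{2k}$ with the space induced from $I_k\boxtimes I_k$.
Factor $w_0$ as the product of the interchange of the two halves and the longest permutations of the halves.
Exactly one of the rank one factors of the interchange is singular.
Thus, $M(s)$ has at most a simple pole on $I(V_k,V_k)$ at $s=b$. If $M^*$ is its residue, then
\[
M_{2k}=\Ind(C_k\boxtimes C_k)\circ M^*\circ\Ind(E_k\boxtimes E_k).
\]
Let $\phi\in\Ind(I'\boxtimes I'')$. Since $M^*$ interchanges the factors, $M_{2k}\phi$ lies in $\Ind(C_kV''\boxtimes C_kV')$.
By Lemma \ref{lem: mtp}, $\sprod{M_{2k}\phi}\phi=0$. By Lemma \ref{lem: positive}, $M_{2k}\phi=0$.
Therefore, $M^*$ vanishes on $I(V',V'')$. This contradicts Lemma \ref{lem: pole}.
\end{proof}

\section{Metic representations and classification}\label{sec: class}

\subsection{The local condition}

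Fix a place $v$. Borrowing a term from \cite{FK86}, we say that a representation $\bas\pi$ of $\GL_r(F_v)$ is \emph{metic} if $\Theta^*_{\bas\pi}\ne0$.
The Grothendieck groups of all the $\GL_r(F_v)$ form a polynomial ring in the essentially square-integrable representations $\delta$.
Let $\mathfrak p$ be the prime ideal generated by those $\delta$ that are nontrivial on the scalars $\mu_n$.

\begin{lemma}\label{lem: metic}
A virtual representation is metic if and only if it does not lie in $\mathfrak p$.
\end{lemma}

\begin{proof}
By \eqref{eq: lift} and \eqref{eq: descent}, $\Theta^*$ vanishes on $\mathfrak p$.
Consider a nontrivial combination of monomials outside $\mathfrak p$. Among their types, choose a composition $\beta$ with the least number $k$ of blocks.
Let $x$ be $n$-regular and elliptic in $\bas G_{\beta,v}$. Only the monomials of type $\beta$, up to order, contribute to the character at $x$.
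They give a nontrivial combination of normalized characters of essentially square-integrable representations of $\bas G_{\beta,v}$ that are trivial on $\mu_n^k$.
By the orthogonality relations, it is nonzero for some $x$. At this $x$, all the terms of \eqref{eq: lift} are equal.
\end{proof}

Let $U(\delta,b)$ be the Langlands quotient of $\delta[\frac{b-1}2]\times\dots\times\delta[\frac{1-b}2]$. We define a divisor $m(\delta)$ of $n$ as follows.
\begin{itemize}
\item If $\delta$ is trivial on $\mu_n$, then $m(\delta)=1$.
\item Otherwise, if $v$ is archimedean, then $m(\delta)=n$.
\item Otherwise, $\delta$ is attached to a Zelevinsky segment of twists of a supercuspidal representation $\rho$, and $m(\delta)$ is the order of the central character of $\rho$ on $\mu_n$.
\end{itemize}

\begin{lemma}\label{lem: speh}
If $v$ is real, assume that $b\le n$. Then $U(\delta,b)$ is metic if and only if $m(\delta)\mid b$.
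\end{lemma}

\begin{proof}
We argue as in \cite{Bad}. Suppose that $v$ is not real. By \cite{Tad}, we have $U(\delta,b)=\det(\delta_{ij})_{1\le i,j\le b}$, where the entries are as follows.

If $v$ is finite and the segment of $\delta$ has length $l$, then $\delta_{ij}$ is attached to a segment of twists of $\rho$ of length $l+j-i$.
It is $1$ if this length is zero and $0$ if it is negative. Let $m$ be the order of the central character of $\rho$ on $\mu_n$.
If $v$ is complex and $\delta(z)=z^l$ on the unit circle, then $\delta_{ij}$ is a character equal to $z^{l+j-i}$ on the unit circle. In this case, let $m=n$.

In both cases, distinct nonzero terms of the determinant are distinct monomials.
Thus, $U(\delta,b)$ is metic if and only if some nonzero term comes from a permutation $w$ with $w(i)\equiv i-l\bmod m$ for all $i$.
If such a $w$ exists, then the multiset of residues of $1,\dots,b$ modulo $m$ is invariant under translation by $l$. This forces $m\mid l$ or $m\mid b$.
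Conversely, if $m\mid l$ we take $w=1$. If $m\mid b$ we take $w(i)\equiv i-l_0\bmod b$, where $l_0$ is the least nonnegative residue of $l$ modulo $m$.

If $v$ is real, the only case to consider is $n=b=2$, with $\delta$ nontrivial on $\mu_2$. Up to a twist, $\delta$ is the sign character or $D_l$ with $l$ even.
Accordingly, $\delta[\frac12]\times\delta[-\frac12]-U(\delta,2)$ is $D_1$ or $D_{l+1}\times D_{l-1}$ (see \cite{BR}). Neither lies in $\mathfrak p$.
\end{proof}

\subsection{The correspondence}

Let $\sigma$ be a unitary cuspidal automorphic representation of $\GL_d(\A)$.
Each $\sigma_v$ is generic, and hence a product $\delta_{v,1}\times\dots\times\delta_{v,k_v}$ of essentially square-integrable representations. Let
\[
a(\sigma)=\operatorname{lcm}_{v,i}\,m(\delta_{v,i}).
\]
It is a divisor of $n$. The local component of $\Speh(\sigma,b)$ at $v$ is $\times_iU(\delta_{v,i},b)$ \cite{MW89}.

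We keep the normalization that automorphic representations are trivial on $A$. The general case follows by twisting.

\begin{theorem}\label{thm: main}
Let $G_r$ be any Kazhdan--Patterson cover of $\GL_r$ over the number field $F$.
\begin{enumerate}
\item For every irreducible $\pi\subset\Aut_r$, there is a unique discrete automorphic representation $\Sh(\pi)$ of $\GL_r(\A)$
with the same Satake parameters at almost all places.
\item The infinitesimal character of $\Sh(\pi)$ is $n$ times that of $\pi$.
At every place $v$, the character of $\pi_v$ on the regular semisimple elements of $H_{r,v}$ is a nonzero multiple of the function $\Theta^*_{\Sh(\pi)_v}$ of \eqref{eq: lift}.
\item The fibers of $\Sh$ are the $X$-orbits. The subspace $\pi\subset\Aut_r$ is determined by $\Sh(\pi)$ and the central character of $\pi$.
\item The following conditions on a discrete representation $\Speh(\sigma,b)$ of $\GL_r(\A)$ are equivalent.
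\begin{enumerate}
\item It lies in the image of $\Sh$.
\item All its local components are metic.
\item $a(\sigma)$ divides $b$.
\end{enumerate}
\item Suppose that $\Sh(\pi)=\Speh(\sigma,ka(\sigma))$. If $k=1$, then $\pi$ is cuspidal.
If $k>1$, then $\pi$ is residual, and its $X$-orbit spans the space $E_k(I_k)$ of residues of Eisenstein series induced from $k$ copies of $\Aut(\sigma,a(\sigma))$.
\end{enumerate}
In particular, $\sigma\mapsto\Aut(\sigma,a(\sigma))$ is a bijection between the cuspidal representations of the groups $\GL_d(\A)$, $d\ge1$,
and the $X$-orbits of cuspidal representations of the groups $G_r$, $r\ge1$.
\end{theorem}

\begin{proof}
The first part follows from Proposition \ref{prop: disc}. The third follows from Proposition \ref{prop: irred} and Lemma \ref{lem: minimal}.

Let $\bas\pi=\Speh(\sigma,b)$. By Proposition \ref{prop: weak} and \eqref{eq: count}, the parameter $(\sigma,b)$ does not occur in the continuous spectrum of either group.
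Thus, Theorem \ref{thm: trace} applies to it.

Suppose that $\bas\pi=\Sh(\pi)$. Take $\xi=\xi_\pi$. Take $S$ so large that it contains a given place, and that $\pi$ and $\bas\pi$ are spherical with the same parameters outside $S$.
By the third part, all the elements of $\Pi$ are $X$-twists of $\pi$. They have the same restriction to $H_{r,S}$, and in particular there are finitely many of them.
For the test function used in the proof of Proposition \ref{prop: weak}, the left-hand side of the trace identity is positive.
Hence, $\bas\Pi=\{\bas\pi\}$ and $\xi_{\bas\pi}=\xi_\pi$. By \eqref{eq: dual},
\[
\abs\Pi\prod_{v\in S}\tr\pi_v(f_v)=\prod_{v\in S}\Theta^*_{\bas\pi_v}(f_v)
\]
whenever the $f_v$ are supported in $H_{r,v}$, have matches, and are $K_v$-finite at the archimedean places. Moreover, both sides are nonzero for some choice.
Varying one $f_v$ at a time and using Propositions \ref{prop: finite} and \ref{prop: arch}, we get the second part. We also get that (a) implies (b).

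Conversely, assume (b), and take $\xi=\xi_{\bas\pi}$ and $S$ large.
We can choose $f_v$ supported in $H_{r,v}$ with $\Theta^*_{\bas\pi_v}(f_v)\ne0$, having regular semisimple support if $v$ is finite and being $K_v$-finite otherwise.
The trace identity shows that $\Pi$ is nonempty. Thus, (b) implies (a).

Finally, fix $\sigma$ and consider the set of $b$ for which these two conditions hold.
By Lemmas \ref{lem: metic} and \ref{lem: speh}, it is nonempty and its least element is $a(\sigma)$.
By Proposition \ref{prop: disc}, it consists of the multiples of the integer $a$ for which $(\sigma,a)$ is cuspidal.
Hence, $a=a(\sigma)$. This proves the equivalence with (c). Together with Lemma \ref{lem: positive}, it also proves the last part.
\end{proof}

\begin{corollary}
Let $\pi$ and $\pi'$ be cuspidal representations of $G_r$ and $G_{r'}$, with lifts $\Speh(\sigma,a)$ and $\Speh(\sigma',a')$. For large $S$,
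\[
L^S(s,\psi(\pi)\times\psi(\pi')^\vee)=\prod_{i=1}^a\prod_{j=1}^{a'}L^S\bigl(s+\tfrac{a+a'}2+1-i-j,\ \sigma\times\sigma'^\vee\bigr).
\]
In particular, this Euler product can be completed to a meromorphic function with finitely many poles and a functional equation.
For $\pi'=\pi$, its rightmost pole is simple and lies at $s=a$, a divisor of $n$.
\end{corollary}

Thus, the Jacquet--Shalika theory, which is assumed in \cite{Suz}, applies as it stands to the cuspidal representations with $a(\sigma)=1$.
For the others, the residual representations still exist, but at the points $\Lambda_k$, which are dilated by $a(\sigma)$.

\begin{remark}
Let $n=2$ and let $\sigma$ be a Hecke character. Then $a(\sigma)=2$ exactly when $\sigma_v(-1)=-1$ for some $v$.
We recover the fact that a theta series in one variable is cuspidal exactly when its character is odd at some place.
\end{remark}

\begin{remark}
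The relation in part (2) of Theorem \ref{thm: main} has the form of the one that defines the local correspondence in \cite{FK86,Zou}.
We have not determined the individual local constants. The proof only shows that their product over $S$ is $\abs\Pi^{-1}$.
\end{remark}

\end{document}
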